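\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\err}{\mathsf e_n}

\begin{document}
\title{Cooperative Contact Process on $\Z$: Discontinuous Extinction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a two-type contact process on $\Z$ in which the types spread in opposite directions and help each other where they meet. The process is attractive and translation invariant, has range two, and all its death rates are positive. We prove that its phase transition is discontinuous, however weak the cooperation. Below the critical birth rate every site eventually stays empty. At the critical rate every finite population dies out, but from any product measure of positive density the process reaches a density bounded below by a constant that does not depend on the initial one. We also obtain box-crossing estimates for the critical one-sided contact process, which has no reflection symmetry.
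\end{abstract}

\section{Introduction}

In the one-sided contact process on $\Z$, each particle dies at rate $1$ and gives birth at rate $\lambda$ onto the site to its right. A birth onto an occupied site has no effect. There is $\lambda_c\in(0,\infty)$ such that the process started from one particle survives with positive probability if $\lambda>\lambda_c$ and dies out if $\lambda<\lambda_c$; see \cite{lig,schonmann}. We will use two further facts about the process started from one particle:
\begin{itemize}
\item if $\lambda<\lambda_c$, the expected number of particles decays exponentially in time \cite{swart};
\item if $\lambda=\lambda_c$, the process dies out almost surely \cite{bgray}.
\end{itemize}
The second fact extends the theorem of Bezuidenhout and Grimmett \cite{bgrim}. By duality, it says that the equilibrium density tends to zero as $\lambda\downarrow\lambda_c$.

We consider the following system of two species. Its state is a pair $(A_t,B_t)$ of subsets of $\Z$, so a site can hold one particle of each type. The parameters are $\lambda>0$, $\kappa>0$ and $\mu\in(0,1]$.
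\begin{itemize}
\item An $A$ at $x$ gives birth onto $x+2$ at rate $\lambda$. A $B$ at $x$ gives birth onto $x-2$ at rate $\lambda$.
\item If $x$ holds both types, then in addition the $A$ gives birth onto $x+1$ at rate $\kappa$, and the $B$ gives birth onto $x-1$ at rate $\kappa$.
\item A particle dies at rate $1$ if it is alone at its site, and at rate $\mu$ otherwise.
\end{itemize}
We call this the \textit{cooperative contact process}. The choice $\mu=1$ is allowed. The dynamics is invariant under translations, and under reflection combined with the exchange of types. It is attractive, so the process started from $(\Z,\Z)$ converges in law to an upper invariant measure $\nu_\lambda$. Put $\varrho(\lambda)=\nu_\lambda(0\in A)$. Our question is whether the population thins out continuously as $\lambda$ is lowered. It does not.

\begin{theorem}\label{main}
Let $\kappa>0$ and $\mu\in(0,1]$, and let $\lambda_c$ be the critical rate of the one-sided contact process.\\
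$(i.)$ If $\lambda<\lambda_c$, then from any initial configuration each site is almost surely empty at all large times. In particular $\varrho(\lambda)=0$.\\
$(ii.)$ If $\lambda=\lambda_c$, then from any finite configuration the process dies out almost surely.\\
$(iii.)$ $\varrho(\lambda_c)>0$.
\end{theorem}

Part $(iii.)$ follows from a stronger statement. At $\lambda_c$, the empty configuration is unstable under any homogeneous perturbation by both types.

\begin{theorem}\label{growth}
Let $\lambda=\lambda_c$. There exist $c,C,\eta>0$, depending only on $\kappa$, with the following property. If $A_0$ and $B_0$ are independent Bernoulli subsets of $\Z$ of any density $p\in(0,1]$, then
$$\limsup_{t\to\infty}\P(A_t\cap[-L,L]=\emptyset)\le Ce^{-cL^\eta}\qquad\text{for all }L\ge1.$$
The same holds for $B_t$.
\end{theorem}

Two-type systems on $\Z$ are usually understood through their interfaces. For the symmetric case of Neuhauser's competition model \cite{neuhauser}, Valesin \cite{valesin} determined when a type becomes extinct and proved that the interface between the types is tight. Related results on tightness and on the motion of the interface are in \cite{cd,ampv,mv,av}. Tightness is also the reason why extinction is expected to be continuous in one dimension. If an active phase and the empty phase were in balance across a tight interface, the two ends of a vacant interval would move as unbiased random walks. Deaths create such intervals at a positive rate, so they would destroy the active phase. This argument is due to Hinrichsen \cite{hinrichsen}. He formulated it for systems without conservation laws or macroscopic currents. Our model has currents, so we do not contradict his claim. Theorem \ref{main} shows that the conclusion fails for attractive two-type contact processes. The interface is then far from tight; see Remark \ref{interface}.

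The closest model in the literature is the symbiotic contact process \cite{osd}, which has symmetric nearest neighbour births and only the interaction given by $\mu$. Simulations find a continuous transition in one dimension \cite{osd,od}. Durrett and Yao \cite{dy} proved that its finite populations die out at the critical point whenever symbiosis lowers that point. In our model the critical point does not depend on $\kappa$ or $\mu$. For one-type systems, discontinuity on $\Z$ has been debated since the triplet creation model of \cite{dt}; see \cite{hinrichsen,park}. In two recent preprints, Durrett reports continuity for creation processes without stirring \cite{dur2} and discontinuity under sufficiently fast stirring \cite{dur1}. We do not use these results. Our theorems involve no stirring and no limiting regime of the parameters.

The idea of producing a discontinuity from critical oriented percolation clusters that run in different directions comes from the jamming percolation models of Toninelli, Biroli and Fisher \cite{tbf,tb}. There, a path that ends on a transversal path is supported by it. Here a particle always needs a parent of its own type, and the help it receives is local and arbitrarily weak, so a different argument is needed. It has three ingredients.

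\begin{itemize}
\item \textbf{Critical paths are almost straight.} In time $t$ they deviate from a straight line by about $w(t)$, where $w(at)\le Ca^{1-\varepsilon}w(t)$. For symmetric oriented percolation, the polynomial bound on the width and the box-crossing property were proved by Duminil-Copin, Tassion and Teixeira \cite{dtt}. We prove what we need without reflection symmetry.
\item \textbf{Two $B$-paths give the $A$'s a second chance.} In the absence of $B$'s, the $A$'s on even sites and those on odd sites evolve independently. An $A$-lineage can change parity when it crosses a path of $B$'s, and change back at the next one. In between it uses an independent copy of the randomness. The probability that this creates a new connection is bounded below in terms of a conditional variance.
\item \textbf{The variance is not too small.} We prove a Harnack inequality for the probability of connecting two arbitrary sets, and deduce a lower bound on the variance averaged over translations.
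\end{itemize}

Together these show that, if occupied $B$-paths are found at spacing $n$, then occupied $A$-paths are soon found at spacing $n/2$, and conversely. Iteration brings the spacing down to a constant. The second ingredient uses the two parity classes in an essential way. We do not know whether the nearest neighbour symbiotic contact process with opposite drifts also has a discontinuous transition.

\section{Paths and their width}\label{paths}

A \textit{Harris system} on $\Z\times\R$ consists of independent Poisson processes of death marks, of rate $1$ at each site, and of arrows $y\to y+1$, of rate $\lambda$ for each $y$. A \textit{path} is a right-continuous function from a time interval to $\Z$ that jumps only along arrows and meets no death mark. We regard a path as visiting both ends of each arrow it uses. For sets $\Phi,\Psi$ of space-time points, $\Phi\to\Psi$ means that some path goes from $\Phi$ to $\Psi$. We will repeatedly use three standard properties.
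\begin{itemize}
\item \textit{Planarity.} Two paths that exchange their order must meet.
\item \textit{Duality.} The law of the system is invariant under translations of $\Z\times\R$, and under $(y,t)\mapsto(-y,-t)$ with the arrows reversed.
\item \textit{Harris' inequality.} Events that are increasing in the arrows and decreasing in the death marks are positively correlated. We call such events increasing.
\end{itemize}

To construct the cooperative process, write the site $2y+i$, with $i\in\{0,1\}$, as $(y,i)$, and call $i$ its \textit{lane}. Put $A^i_t=\{y:2y+i\in A_t\}$, and define $B^i_t$ likewise. Each type has its own independent Harris system in each lane. For the $B$'s, the arrows point to the left. Each death mark is declared \textit{strong} with probability $\mu$. A strong mark always kills, and the other marks kill only a particle that is alone. Finally we add \textit{bridges} at rate $\kappa$. An $A$-bridge leads from $(y,0)$ to $(y,1)$, or from $(y,1)$ to $(y+1,0)$. The $B$-bridges are the mirror images. A bridge produces a birth if its starting site holds both types. Paths, as defined above, do not use bridges. A path that starts from a point occupied by its type is occupied throughout.

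We now describe paths at $\lambda=\lambda_c$. For $u\in\R$ and compact intervals $I,J$, the \textit{$u$-box} $I\times J$ is the set $\{(y,t):y-ut\in I,\ t\in J\}$. It has width $|I|$ and duration $|J|$. A \textit{vertical crossing} is a path on $J$ that stays in the box. A \textit{rightward crossing} is a path $\gamma$ on some $[s,s']\subset J$ with $\gamma(s)-us\le\min I$ and $\gamma(s')-us'\ge\max I$. Leftward crossings are defined symmetrically. The existence of a crossing depends only on the marks within spatial distance $1$ of the box.

The next proposition provides a distinguished slope $v$. We call $y-vt$ the \textit{position} of the point $(y,t)$, and a \textit{box} will mean a $v$-box. Throughout, $c$ and $C$ are positive constants that may change from line to line.

\begin{proposition}\label{width}
Let $\lambda=\lambda_c$. There exist $v\ge1$, $\varepsilon\in(0,1)$ and a nondecreasing function $w:(0,\infty)\to[1,\infty)$ with the following properties.\\
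$(i.)$ $w(at)\le Ca^{1-\varepsilon}w(t)$ for $a\ge1$ and $t>0$. In particular, $w(t)\le Ct^{1-\varepsilon}$ for $t\ge1$.\\
$(ii.)$ Let $I$ be an interval, $s\in\R$ and $a,t>0$. With probability at least $1-Ce^{-ca}$, every path whose position at time $s$ is in $I$ has position within $aw(t)$ of $I$ at all times in $[s-t,s+t]$ at which it is defined.\\
$(iii.)$ A box of width $aw(t)$ and duration $t$ has a vertical crossing with probability at least $1-Ce^{-ca}$.\\
$(iv.)$ For $a,\eta>0$ there is $c(a,\eta)>0$ such that, for every large $n$, some $k\in[4,n]$ has the following properties. First, $w(k)\ge\frac12n^{-\eta}w(n)$. Second, every box of width $aw(k)$ and duration $k/2$ has a rightward crossing with probability at least $c(a,\eta)$, and the same holds for leftward crossings.
\end{proposition}

The proof is postponed to Section \ref{rsw}.

\section{Connections between sets}\label{connections}

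In this section there is a single Harris system, with $\lambda=\lambda_c$. We show that moving the target slightly cannot reduce a connection probability by much, whatever the source and the target are. From now on $n$ is a large real number, and
$$\eta=\varepsilon^2/6,\qquad N=\lceil n^\eta\rceil.$$
We write $\err$ for any nonnegative quantity bounded by $Ce^{-cn^\eta}$.

Let $0<k\le n/(2N)$ and $h=w(k)$. The time interval $[0,n]$ contains the \textit{blocks} $J_i=[n-2ik,\,n-2(i-1)k]$, $1\le i\le N$. \textit{Cell} $j$ is the set of positions $[jh,(j+1)h)$. A path is \textit{tame} in a block if its position oscillates by at most $a_0h$ during that block, where $a_0$ is the constant in the next lemma.

\begin{lemma}\label{tame}
There is $a_0$, independent of $n$ and $k$, such that with probability at least $1-\err$ every path $\gamma$ on $[0,n]$ with $|\gamma(n)|\le n^2$ is tame in more than $N/2$ blocks.
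\end{lemma}

\begin{proof}
Let $Y_{i,j}$ be the least integer $y\ge1$ such that all paths that are in cell $j$ at the end of $J_i$ stay in the cells $j-y,\dots,j+y$ during $J_i$. These variables are independent for different $i$. By Proposition \ref{width}$(i.)$ and $(ii.)$ they have uniformly exponential tails. Let $C_1$ be a uniform bound for $\E(2Y_{i,j}+1)$, and put $\theta=e^2(C_1+1)^2$. Choose $y_0$ such that
$$\E\big[(2Y_{i,j}+1)\,\theta^{\one\{Y_{i,j}>y_0\}}\big]\le C_1+1,$$
and put $a_0=2y_0+1$. For a fixed $j_1$, the sum
$$\sum_{j_2,\dots,j_{N+1}}\ \prod_{i=1}^N\one\{|j_{i+1}-j_i|\le Y_{i,j_i}\}\,\theta^{\one\{Y_{i,j_i}>y_0\}}$$
has expectation at most $(C_1+1)^N$. A path that ends in cell $j_1$ and is not tame in at least $N/2$ blocks contributes a term of size at least $\theta^{N/2}$. Such a path therefore exists with probability at most $e^{-N}$. There are at most $Cn^2$ choices of $j_1$.
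\end{proof}

Choose $a_1$ such that, for every $k$, a box of width $a_1w(k)$ and duration $2k$ has a vertical crossing with probability at least $1/2$. We now fix $k$ by applying Proposition \ref{width}$(iv.)$ with $a=2a_0+1+4v+a_1$ and with $n/(2N)$ in place of $n$. Then
\begin{equation}\label{hbound}
cn^{-2\eta}w(n)\le h\le w(n).
\end{equation}

Let $\Phi$ be a set of points with times at most $0$, and $\Psi$ a set of points with times at least $n$. Let $m_i$ be the midpoint of $J_i$, and put $S_j=[(j-a_0)h,(j+1+a_0)h]$. Define
\begin{align*}
E_{i,j}&=\{\text{some path from $\Phi$ to time $m_i$ has position in $S_j$ during $[m_i-k,m_i]$}\},\\
F_{i,j}&=\{\text{some path from time $m_i$ to $\Psi$ has position in $S_j$ during $[m_i,m_i+k]$}\}.
\end{align*}
For fixed $i$, the families $(E_{i,j})_j$ and $(F_{i,j})_j$ are independent.

\begin{lemma}\label{glue}
If $z,j_0\in\Z$, $\tau\in[0,2]$ and $|z+v\tau-j_0h|\le2vh$, then for every $i$,
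$$\P\big(\Phi\to\Psi+(z,-\tau)\big)\ge c\,\P\Big(\bigcup_jE_{i,j}\cap F_{i,j-j_0}\Big).$$
\end{lemma}

\begin{proof}
Write $m=m_i$. Let $F'_j$ be the event $F_{i,j-j_0}$ translated by $(z,-\tau)$. Let $\mathcal H$ be generated by the marks outside the time interval $[m-k,m+k-\tau]$, and put $p_j=\P(E_{i,j}|\mathcal H)$ and $q_j=\P(F'_j|\mathcal H)$. The sequences $(p_j)$ and $(q_j)$ are independent. So their joint law is that of the conditional probabilities of $E_{i,j}$ and $F_{i,j-j_0}$ given the marks outside $J_i$. Hence
\begin{equation}\label{union}
\P\Big(\bigcup_jE_{i,j}\cap F_{i,j-j_0}\Big)\le\E\min\Big(1,\sum_jp_jq_j\Big).
\end{equation}

Let $[x_1,x_2]$ be $S_j$ enlarged by $2vh$ on each side, and let $x_3=x_2+a_1h$. Let $G_j$ be the event that there are
\begin{itemize}
\item a rightward crossing of $[x_1,x_3]\times[m-k,m-k/2]$,
\item a vertical crossing of $[x_2,x_3]\times[m-k,m+k/2]$,
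\item a leftward crossing of $[x_1,x_3]\times[m,m+k/2]$.
\end{itemize}
This event is independent of $\mathcal H$, because $k\ge4$. By Harris' inequality and the choice of $k$, $\P(G_j)\ge c$.

On $E_{i,j}\cap F'_j\cap G_j$ we have $\Phi\to\Psi+(z,-\tau)$. Indeed, the paths given by $E_{i,j}$ and $F'_j$ have positions in $[x_1,x_2]$ during $[m-k,m-k/2]$ and $[m,m+k/2]$ respectively. By planarity we can pass from the first of them to the three crossings in turn, and then to the second.

Given $\mathcal H$, the event $E_{i,j}\cap F'_j\cap G_j$ has probability at least $cp_jq_j$, by Harris' inequality. It depends only on marks with positions in $[x_1-1,x_3+1]$. These events are thus conditionally independent when $j$ ranges over one residue class modulo $\lceil a\rceil+3$. Choosing the best class, we see that their union has conditional probability at least $c\min(1,\sum_jp_jq_j)$. Now use (\ref{union}).
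\end{proof}

\begin{proposition}\label{harnack}
Assume that any path $\gamma$ from $\Phi$ to $\Psi$ must have $|\gamma(n)|\le n^2$. If $z\in\Z$, $\tau\in[0,2]$ and $|z+v\tau|\le2vh$, then
$$\P\big(\Phi\to\Psi+(z,-\tau)\big)\ge\frac cN\,\P(\Phi\to\Psi)-\err.$$
\end{proposition}

\begin{proof}
Suppose a path from $\Phi$ to $\Psi$ is tame in $J_i$ and is in cell $j$ at time $m_i$. Then $E_{i,j}\cap F_{i,j}$ occurs. By Lemma \ref{tame},
$$\P(\Phi\to\Psi)\le\sum_{i=1}^N\P\Big(\bigcup_jE_{i,j}\cap F_{i,j}\Big)+\err.$$
Apply Lemma \ref{glue} with $j_0=0$.
\end{proof}

We can now prove the variance bound announced in the Introduction.

\begin{proposition}\label{variance}
Let $\xi,D\subset\Z$ with $D\subset[vn-2n,vn+2n]$. Assume that the box $[-2n,2n]\times[0,n]$ has a vertical crossing starting in $\xi$ with probability at least $1/2$, and a vertical crossing ending in $D$ with probability at least $1/2$. Put $P(z)=\P(\xi\times\{0\}\to(D+z)\times\{n\})$. Then
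$$\sum_{|z|\le5n}P(z)(1-P(z))\ge\frac{ch}{nN}\sum_{|z|\le5n}(1-P(z)).$$
\end{proposition}

\begin{proof}
Split the integers of $[-5n,5n]$ into $U=\{z:P(z)\ge1/2\}$ and $V=\{z:P(z)<1/2\}$.

Suppose first that $U\ne\emptyset$. On $U$ we have $P(1-P)\ge(1-P)/2$. At least $\min(\#V,\lfloor h\rfloor)\ge c(h/n)\#V$ points of $V$ lie within distance $h$ of $U$. At each of them $P\ge c/N$ by Proposition \ref{harnack}, so that $P(1-P)\ge c/N$. Adding the contributions of $U$ and $V$ gives the result.

Suppose now that $U=\emptyset$. It is enough to prove that $\sum_{|z|\le5n}P(z)\ge ch/N$. Take $\Phi=\xi\times\{0\}$ and $\Psi=D\times\{n\}$, and look for the two crossings of the hypothesis in two independent Harris systems. By Lemma \ref{tame}, with probability at least $1/5$ both exist and are tame in a common block. The families $(E_{i,j})_j$ and $(F_{i,j})_j$ are also independent in a single system. So for some $i$,
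$$\sum_{j_0:\,|j_0h|\le4n+2h}\P\Big(\bigcup_jE_{i,j}\cap F_{i,j-j_0}\Big)\ge\frac1{5N}.$$
For each $j_0$, apply Lemma \ref{glue} with $\tau=0$ to the integers $z\in[j_0h,(j_0+1)h)$. There are at least $h/2$ of them, and they lie in $[-5n,5n]$. Summing gives the bound.
\end{proof}

\section{Extinction}

In this section only, sites are given in the original coordinate $x$. Every $A$ has an \textit{ancestral line} going back to time $0$. This line is nondecreasing in time and avoids the strong $A$-death marks. An \textit{$A$-barrier} is a walk that jumps one step to the right whenever there is a strong $A$-death mark at its site. It has speed $\mu$. An ancestral line that starts at or to the right of an $A$-barrier stays so forever. We define $B$-barriers symmetrically; they have speed $-\mu$.

\begin{proof}[Proof of Theorem \ref{main}$(i.)$]
Suppose first that $[-2L,2L]$ is empty at time $0$, where $L$ is a large integer. Define the cones
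$$W=\{(x,t):|x|\le L+\mu t/2\},\qquad W'=\{(x,t):|x|\le L/2+\mu t/4\}.$$
Let $\mathcal E_L$ be the event that
\begin{itemize}
\item the $A$-barrier started at $2L$ and the $B$-barrier started at $-2L$ never enter $W$;
\item no $A$-path from a point within distance $2$ of the left side of $W$ reaches $W'$, and no $B$-path from a point within distance $2$ of the right side of $W$ reaches $W'$.
\end{itemize}
The first condition has probability tending to $1$ as $L\to\infty$. Consider a path that starts during $[j,j+1]$ and violates the second condition, and put $d=L/2+\mu j/4-2$. The path either lasts longer than $d/(100(\lambda+1))$, or makes at least $d/4$ jumps within that time. By subcritical exponential decay and a Poisson tail bound, such a path exists with probability at most $Ce^{-cd}$. Summing over $j$, we get $\P(\mathcal E_L)>0$ for large $L$.

We claim that $W'$ stays empty on $\mathcal E_L$. Let $\sigma$ be the first time at which $W$ contains a doubly occupied site. Until $\sigma$, no bridge starting in $W$ is used, and every death mark in $W$ is effective. So the parts of ancestral lines that lie in $W$ are paths. The $A$-lines that start to the right of $2L$ never enter $W$. Those that start to the left of $-2L$ cannot reach $W'$ by time $\sigma$, by the second condition. Thus, up to and including time $\sigma$, all $A$'s in $W$ are to the left of $W'$. Likewise all $B$'s in $W$ are to the right of $W'$. This forces $\sigma=\infty$ and proves the claim.

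With positive probability, the marks in the time interval $[0,1]$ empty $[-2L,2L]$ whatever the initial configuration, and $\mathcal E_L$ shifted by one time unit occurs. By ergodicity under spatial shifts, some translate of this event occurs almost surely. The corresponding translate of $W'$ eventually contains every site.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}$(ii.)$]
Start an $A$-barrier to the left of all particles and a $B$-barrier to the right of all particles. At an almost surely finite stopping time, the first is strictly to the right of the second. After that time no site is ever doubly occupied. The system then consists of four critical one-sided contact processes started from finite sets, and they all die out.
\end{proof}

\begin{remark}\label{interface}\rm
Let $\lambda=\lambda_c$ and $A_0=B_0=\Z\cap(-\infty,0]$. The interface between the active phase and the empty phase contains the interval $(\sup B_t,\sup A_t]$. The $B$-barrier gives $\limsup_t\,(\sup B_t)/t\le-\mu$. The paths of one lane give $\liminf_t\,(\sup A_t)/t\ge2v$, by (\ref{speeds}) and (\ref{means}) below. So the interface grows linearly, in contrast with the competition model of \cite{valesin}.
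\end{remark}

\section{Survival at the critical point}

Let $\lambda=\lambda_c$, and start the process as in Theorem \ref{growth}. We return to lane coordinates. Constants may depend on $\kappa$, but not on $\mu$, $p$ or time. Let $b_t(n)$ be the probability that there is no $A$-path $\gamma$ in lane $0$ with
$$\gamma(t)\in A^0_t,\qquad|\gamma(t+r)-vr|\le n\quad\text{for all }r\in[0,10n].$$
By symmetry, we get the same probability if we shift the condition by an integer, change the lane, or replace $A$ by $B$ and $v$ by $-v$. We will bound $b_t(n/2)$ in terms of the values $b_s(n)$ for $s\le t$.

Put $T=10n$, $K=\lceil nN^3/h\rceil$ and $\Theta=\Theta(n)=KT$. By (\ref{hbound}), $K\le Cn^{1+5\eta}/w(n)$. Using Proposition \ref{width}$(i.)$ twice,
\begin{equation}\label{narrow}
w(2\Theta)\le CK^{1-\varepsilon}w(n)\le Cn^{1-\varepsilon+5\eta}w(n)^\varepsilon\le Cn^{1-\varepsilon^2+5\eta}=Cn^{1-\eta}.
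\end{equation}
So paths remain narrow on the scale $n$ during the whole time $\Theta$.

Fix $t\ge\Theta$, and take $(0,t)$ as the origin for positions. Let $I$ be the set of points at time $t+5n$ with position in $[-n/4,n/4]$. For $s\in[t-\Theta,t]$, define
$$D_s=\{y:(y,s)\to I\text{ by an $A$-path in lane }0\},\qquad u(s)=\P(A^0_s\cap D_s=\emptyset).$$
Let $\mathcal V$ be the event that $D_{t-\Theta}\ne\emptyset$ and that all $A$-paths in lane $0$ that end in $I$ have positions in $[-n/2,n/2]$ from time $t-\Theta$ on. By (\ref{narrow}) and Proposition \ref{width}$(ii.)$ and $(iii.)$, $\P(\mathcal V^c)\le\err$. In particular,
\begin{equation}\label{bu}
b_t(n/2)\le u(t)+\err.
\end{equation}

Now fix $s\in[t-\Theta,t-T]$. Let $f$ be the indicator of $\{A^0_s\cap D_s\ne\emptyset\}$. Let $\mathcal G_0$ be generated by the initial configuration and all the marks, except those of the lane $0$ Harris system of the $A$'s with times in $[s+5n,s+6n]$. Put $P_0=\E(f|\mathcal G_0)$. The following lemma is the only place where cooperation is used.

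\begin{lemma}\label{switch}
$\displaystyle u(s)-u(s+T)\ge\frac cN\,\E[P_0(1-P_0)]-Cb_s(n)-\err.$
\end{lemma}

\begin{proof}
Take as new space-time origin the point at time $s$ with position in $[0,1)$. Positions change by less than $1$, and the time interval $[s,s+T]$ becomes $[0,T]$. We relabel the times of $A$, $B$ and $D$ accordingly. Since $f=1$ implies $A^0_T\cap D_T\ne\emptyset$, the left-hand side of the lemma equals
\begin{equation}\label{gain}
\P(f=0,\ A^0_T\cap D_T\ne\emptyset).
\end{equation}

\textit{Two $B$-paths.} Let $\beta$ be the leftmost $B$-path in lane $0$ that starts in $B^0_0$ and satisfies $|\beta(r)-\lfloor6vn\rfloor+vr|\le n$ on $[0,T]$. Let $\beta'$ be the leftmost $B$-path in lane $1$ that starts in $B^1_0$ and satisfies $|\beta'(r)-\lfloor16vn\rfloor+vr|\le n$ on $[0,T]$. The event $\mathcal L$ that both exist belongs to $\mathcal G_0$ and has probability at least $1-2b_s(n)$. We work on $\mathcal L$, and put $\beta''(r)=\beta'(r-1)+1$ for $r\in[1,T]$.

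The positions of $\beta$ and $\beta''$ at time $r$ are within $n+v+2$ of $2v(3n-r)$ and $2v(8n-r)$ respectively. So $\beta$ passes from the right to the left of the box $Q=[-n,n]\times[0,T]$ during $(n,5n-2)$, and $\beta''$ does so during $(6n+2,10n)$.

Consider $A$-paths in lane $0$ that stay in $Q$. Let $\Phi$ be the set of points at which such a path, started from $A^0_0\times\{0\}$, meets $\beta$ for the first time. Let $\Psi$ be the set of points at which such a path, ending in $D_T\times\{T\}$, meets $\beta''$ for the last time. Both sets are finite and $\mathcal G_0$-measurable. Let $g$ be the indicator that $\Phi\to\Psi$ by an $A$-path in lane $0$. An $A$-path that crosses $Q$ vertically must meet $\beta$ and then $\beta''$. Therefore
\begin{equation}\label{fg}
f=g\quad\text{on }\mathcal L\cap\mathcal V.
\end{equation}

Call an $A$-arrow or $A$-death mark of lane $0$ \textit{inner} if it lies entirely in the region $\{(y,r):1\le r\le T,\ \beta(r)\le y\le\beta''(r)\}$, and \textit{outer} otherwise. The $A$-paths are nondecreasing, while $\beta$ and $\beta''$ are nonincreasing. Hence $\Phi$ and $\Psi$ do not depend on the inner marks, and a path from $\Phi$ to $\Psi$ does not depend on the outer marks.

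Let $\mathcal G$ be generated by the past up to time $0$, the $B$-arrows, $\beta$, $\beta'$ and the outer marks. Given $\mathcal G$, the following marks in $[0,T]$ are independent Poisson processes with their original rates:
\begin{itemize}
\item the inner marks, the $A$-marks of lane $1$ and the $A$-bridges;
\item the $B$-death marks strictly to the right of $\beta$ in lane $0$, and those strictly to the right of $\beta'$ in lane $1$.
\end{itemize}
The last item holds because the event that a given trajectory is the leftmost path does not involve death marks to its right. Define
$$P_1=\P(\Phi\to\Psi),\qquad P_2=\P\big(\Phi+(0,1)\to\Psi-(1,1)\big),$$
where the probabilities refer to an independent Harris system, with $\Phi$ and $\Psi$ held fixed. Then $P_1=\E(g|\mathcal G)$. We apply Proposition \ref{harnack} in the time interval $[5n,6n]$, with $z=-1$ and $\tau=2$. Its hypothesis holds because paths are monotone. We get
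\begin{equation}\label{p2}
P_2\ge cP_1/N-\err.
\end{equation}

\textit{The detour through lane $1$.} We claim that, on $\mathcal L$,
\begin{equation}\label{detour}
\P(g=0,\ A^0_T\cap D_T\ne\emptyset\mid\mathcal G)\ge c\,(1-P_1)P_2.
\end{equation}
We impose three conditions, on three conditionally independent sets of marks.

(a) There are $(y,r)\in\Phi$ and $(y',r')\in\Psi$ such that the lane $1$ system of the $A$'s has a path from $(y,r+1)$ to $(y'-1,r'-1)$, and has no death mark on $\{y\}\times[r,r+1]$ or on $\{y'-1\}\times[r'-1,r']$.

This has probability at least $e^{-2}P_2$. To see it, first take the latest $(y,r)$ for which a connecting path exists. That choice is determined by the marks after time $r+1$, so the requirement on the first segment costs a factor $e^{-1}$. Then take the earliest $(y',r')$ for which a connection exists, from any point of $\Phi$, with the first requirement satisfied. That choice is determined by the marks before time $r'-1$, so the second segment costs another factor $e^{-1}$. When (a) holds, we fix such a pair of points as a function of the lane $1$ marks.

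(b) There is an $A$-bridge, and there is no $B$-death mark, at the site $(y,0)$ during $(r,r+1)$. The same is true at the site $(y'-1,1)$ during $(r'-1,r')$.

The two segments start on $\beta$ and $\beta'$ respectively, and they lie on or to the right of these paths. So (b) has conditional probability at least $e^{-2}(1-e^{-\kappa})^2$.

(c) We have $g=0$, and the lane $0$ system of the $A$'s has no death mark on $\{y\}\times(r,r+1]$ or on $\{y'\}\times[r'-1,r')$.

To estimate this, let $\mathcal K$ be the following event for the inner marks. There is no arrow out of $y$ during $(r,r+2]$, and there is a death mark at $y$ during $(r+1,r+2]$. There is no arrow into $y'$ during $[r'-2,r')$, and there is a death mark at $y'$ during $[r'-2,r'-1)$. The event $\mathcal K$ is decreasing and has a fixed positive probability. By Harris' inequality, $\{g=0\}\cap\mathcal K$ has conditional probability at least $c(1-P_1)$. On $\mathcal K$, no path from $\Phi$ to $\Psi$ can use either segment in (c). So $\{g=0\}\cap\mathcal K$ does not depend on the death marks of these segments, and (c) has conditional probability at least $ce^{-2}(1-P_1)$.

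Suppose that (a), (b) and (c) hold. The site $(y,0)$ holds both types during $(r,r+1)$, so the first bridge places an $A$ at $(y,1)$. A descendant of this particle reaches $(y'-1,1)$ at time $r'-1$, and that site holds both types until time $r'$. The second bridge places an $A$ at $(y',0)$, which is alive at time $r'$. As $(y',r')\in\Psi$, we get $A^0_T\cap D_T\ne\emptyset$. This proves (\ref{detour}).

\textit{Comparison of variances.} By (\ref{fg}), (\ref{p2}) and (\ref{detour}), the probability (\ref{gain}) is at least $(c/N)\,\E[P_1(1-P_1);\mathcal L]-\err$. Now $P_1$ is $\mathcal G_0$-measurable, and $P_0$ is the best $\mathcal G_0$-measurable approximation of $f$ in $L^2$. Thus
\begin{align*}
\E[P_0(1-P_0);\mathcal L]&=\E[(f-P_0)^2;\mathcal L]\le\E[(f-P_1)^2;\mathcal L]\\
&\le\E[(g-P_1)^2;\mathcal L]+\err=\E[P_1(1-P_1);\mathcal L]+\err.
\end{align*}
Since $\P(\mathcal L^c)\le2b_s(n)$, the lemma follows.
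\end{proof}

\begin{proposition}\label{recursion}
For all large $n$,
\begin{align}
b_t(n/2)&\le n^2\sup_{s\in[t-\Theta,t]}b_s(n)+Ce^{-cn^\eta}&&\text{if }t\ge\Theta(n),\label{late}\\
b_t(n/2)&\le Ce^{-cpn^\eta}&&\text{if }t\le\Theta(n).\label{early}
\end{align}
\end{proposition}

\begin{proof}
Let $t\ge\Theta$ and $s\in[t-\Theta,t-T]$. Let $\xi$ be the set of sites reached at time $s+5n$ by $A$-paths in lane $0$ from $A^0_s\times\{s\}$. Put $D=D_{s+6n}$. Let $P(z)$ be the probability that $\xi\times\{s+5n\}\to(D+z)\times\{s+6n\}$, with $\xi$ and $D$ held fixed. Then $P_0=P(0)$ and $u(s)=\E(1-P_0)$. The set $\xi$ has a translation invariant law and is independent of $D$. So every $P(z)$ has the same law as $P_0$.

Move the origin to the point at time $s+5n$ with position in $[0,1)$. The first crossing in Proposition \ref{variance} exists with probability at least $1-b_s(n)$. The second crossing and the condition on $D$ are guaranteed by $\mathcal V$. By Markov's inequality, the pair $(\xi,D)$ satisfies the hypotheses of that proposition with probability at least $1-2b_s(n)-\err$. Taking expectations in its conclusion gives
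$$\E[P_0(1-P_0)]\ge\frac{ch}{nN}\big(u(s)-2b_s(n)-\err\big).$$
Together with Lemma \ref{switch}, this yields
$$u(s+T)\le\Big(1-\frac{ch}{nN^2}\Big)u(s)+Cb_s(n)+\err.$$
We iterate $K$ times, starting from $s=t-\Theta$. The factor in front of $u(t-\Theta)$ is then at most $e^{-cN}$. Since $CK\le n^2$ for large $n$, (\ref{late}) follows from (\ref{bu}).

Now let $t\le\Theta$. By (\ref{narrow}) and Proposition \ref{width}$(iii.)$, the box $[-n/2,n/2]\times[0,t+5n]$ contains at least $cn^\eta$ disjoint boxes of the same duration, each of which has a vertical crossing with probability at least $1/2$. Independently for each box, there is a crossing that starts in $A^0_0$ with probability at least $p/2$. This gives (\ref{early}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}]
We first record an elementary fact. Let $\varphi\ge0$ satisfy $\varphi(n/2)\le n^2\varphi(n)+C_1e^{-c_1n^\eta}$ for $n\ge n_0$. Suppose also that $\varphi(n)=O(e^{-c_2n^\eta})$ for some $c_2>0$. Iterating $j$ times produces a factor of at most $(2^jn)^{2j}\le\exp(C\log^2(2^jn))$. The remainder therefore vanishes as $j\to\infty$, and for $n\ge n_0$,
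\begin{equation}\label{iterate}
\varphi(n)\le C_1\sum_{j\ge1}(2^jn)^{2j}e^{-c_1(2^jn)^\eta}\le C'e^{-c_1n^\eta/2}.
\end{equation}
The constant $C'$ depends only on $C_1$, $c_1$ and $\eta$.

Fix $t$ and take $\varphi(n)=\sup_{s\le t}b_s(n)$. By Proposition \ref{recursion}, the first hypothesis holds with $c_1=cp$. The second follows from (\ref{early}), because $\Theta(n)\to\infty$. The resulting bound (\ref{iterate}) does not depend on $t$. Hence $\sup_tb_t(n)=O(e^{-cpn^\eta})$.

Next take $\varphi(n)=\limsup_{t\to\infty}b_t(n)$. We have just verified the second hypothesis for this function. By (\ref{late}), the first holds with constants that do not depend on $p$. So $\limsup_tb_t(n)\le Ce^{-cn^\eta}$ uniformly in $p$. Finally, $\P(A_t\cap[-2n,2n]=\emptyset)\le b_t(n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}$(iii.)$]
Apply Theorem \ref{growth} with $p=1$, and with an integer $L$ so large that the bound is below $1/2$. Then $(2L+1)\varrho(\lambda_c)\ge1/2$.
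\end{proof}

\section{Estimates for the critical one-sided contact process}\label{rsw}

We now prove Proposition \ref{width}. As in \cite{dur84,dtt}, the tools are subadditivity of the edges and a finite-size criterion for survival. Define
$$r_t=\sup\{y:(-\infty,0]\times\{0\}\to(y,t)\},\qquad l_t=\inf\{y:[0,\infty)\times\{0\}\to(y,t)\}.$$
By the subadditive ergodic theorem (see \cite{lig}, Section VI.2), almost surely
\begin{equation}\label{speeds}
r_t/t\to\inf_s\E r_s/s,\qquad l_t/t\to\sup_s\E l_s/s.
\end{equation}
If $\lambda>\lambda_c$, then $l_t\le r_t$ for all $t$ with positive probability. Hence $\E l_s/s\le\E r_t/t$ for all $s,t>0$. Letting $\lambda\downarrow\lambda_c$, we get the same inequality at $\lambda=\lambda_c$, which we assume from now on.

Put $v=\sup_s\E l_s/s$. We have $v\ge1$, because $l_t$ is nondecreasing and jumps at rate $1$. Define
$$X^+_t=r_t-vt,\qquad X^-_t=vt-l_t,\qquad M^\pm_t=\sup_{s\le t}X^\pm_s,\qquad w^\pm(t)=1+\E M^\pm_t,$$
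and let $w=w^+$. By construction,
\begin{equation}\label{means}
\E X^\pm_t\ge0.
\end{equation}

Restarting from a full half-line at time $s$ gives
\begin{equation}\label{restart}
M^\pm_{s+t}\le\max(M^\pm_s,\,X^\pm_s+\tilde M^\pm_t),
\end{equation}
where $\tilde M^\pm_t$ is an independent copy of $M^\pm_t$. So $w^\pm$ are subadditive. Restarting when $X^\pm$ first exceeds $x$ gives $\P(M^\pm_t>x+x'+1)\le\P(M^\pm_t>x)\,\P(M^\pm_t>x')$. Hence
\begin{equation}\label{tail}
\P(M^\pm_t>aw^\pm(t))\le Ce^{-ca}.
\end{equation}

Over a time interval of length $t$, the paths that start at positions at most $x$ stay below $x$ plus a copy of $M^+_t$. By duality, the paths that end at positions at least $x$ stay above $x$ minus a copy of $M^+_t$. The mirror statements hold with $M^-_t$. We also note that a $u$-box of width $W+1$ contains a translate, by an element of $\Z\times\R$, of any $u$-box of width $W$ and the same duration.

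\begin{lemma}\label{vertical}
For either sign, a box of width $aw^\pm(t)$ and duration $t$ has a vertical crossing with probability at least $1-Ce^{-ca}$.
\end{lemma}

\begin{proof}
We treat the sign $+$; the other is the same. By (\ref{means}), the negative part of $X^+_t$ has mean at most $w(t)$. So $X^+_t\ge-6w(t)$ with probability at least $5/6$. By Markov's inequality and the two confinement statements above, with probability at least $1/2$ a path from $(-\infty,0]\times\{0\}$ to $(r_t,t)$ has all its positions in $[-12w(t),6w(t)]$. Every box of width $19w(t)$ and duration $t$ is thus crossed with probability at least $1/2$. Disjoint boxes are crossed vertically independently.
\end{proof}

\begin{lemma}\label{criterion}
There is $\delta_0>0$ such that no $u\in\R$, $W\ge1$ and $S>0$ satisfy both of the following:\\
$(a)$ every $u$-box of width $W$ and duration $2S$ has a vertical crossing with probability greater than $1-\delta_0$;\\
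$(b)$ every $u$-box of width $5W$ and duration $S$ has a rightward crossing with probability greater than $1-\delta_0$.\\
The same is true with leftward crossings in $(b)$.
\end{lemma}

\begin{proof}
Call $(i,j)\in\Z^2$ open if the $u$-box $[2iW,(2i+1)W]\times[(j-1)S,(j+1)S]$ has a vertical crossing and the $u$-box $[2iW,(2i+5)W]\times[jS,(j+1)S]$ has a rightward crossing. If $(i,j)$ is open, its rightward crossing meets its vertical crossing. Later it meets the vertical crossings of $(i+1,j+1)$ and $(i+2,j+1)$, if these are open. So an infinite sequence of open points with steps $(1,1)$ and $(2,1)$ yields an infinite path.

The range of dependence of this field is bounded by an absolute constant. If $(a)$ and $(b)$ hold, then for some $\lambda<\lambda_c$ every point is open with probability greater than $1-3\delta_0$, because the boxes have bounded size. For small $\delta_0$ the field then dominates supercritical oriented percolation \cite{lss}. This contradicts the definition of $\lambda_c$. The leftward case is the mirror image.
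\end{proof}

\begin{lemma}\label{compare}
$cw^+(t)\le w^-(t)\le Cw^+(t)$ for all $t>0$.
\end{lemma}

\begin{proof}
We prove $w^+\le Cw^-$; the other bound is obtained by exchanging the directions. We may assume that $W:=\E M^+_t/20\ge1$. By (\ref{tail}) and the Paley--Zygmund inequality, $\P(M^+_t>10W)\ge c$. So a box of width $5W$ and duration $t$ has a rightward crossing with probability at least $c$. By independence in time, condition $(b)$ of Lemma \ref{criterion} holds with $u=v$ and $S=mt$, for a large constant $m$. Condition $(a)$ must then fail. Lemma \ref{vertical} gives $W\le Cw^-(2mt)\le2mCw^-(t)$.
\end{proof}

Parts $(ii.)$ and $(iii.)$ of Proposition \ref{width} follow from (\ref{tail}), the confinement statements, and Lemmas \ref{vertical} and \ref{compare}.

\begin{proof}[Proof of Proposition \ref{width}$(i.)$]
Fix $t$ and a large integer $q$. Put $\omega=w(t)$ and $u=v+\omega/t$. Restarting at the multiples of $t$, we get $X^+_s\le\zeta_1+\dots+\zeta_i$ for $s\le it$, where the $\zeta_i$ are independent copies of $1+M^+_t$. They have mean $\omega$ and variance at most $C\omega^2$. By Doob's inequality,
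\begin{equation}\label{doob}
R:=\sup_{s\le qt}(r_s-us)\quad\text{satisfies}\quad\E R\le C\sqrt q\,\omega.
\end{equation}

We claim that there is $\delta\in(0,1)$ such that, for all large $q$ and all $t$,
\begin{equation}\label{defect}
\P\big(X^+_{qt}<(1-\delta)q\omega\big)\ge\delta_0/2.
\end{equation}
Suppose that (\ref{defect}) fails. Then $r_{qt}-uqt\ge-\delta q\omega$ with probability greater than $1-\delta_0/2$. By (\ref{doob}) and its dual version, the $u$-box $[-2\delta q\omega,\delta q\omega]\times[0,qt]$ has a vertical crossing with probability at least $1-\delta_0/2-C/(\delta\sqrt q)$. For large $q$, condition $(a)$ of Lemma \ref{criterion} thus holds with $W=3\delta q\omega+1$ and $S=qt/2$.

We now check condition $(b)$ for leftward crossings. Let $s\ge t$ and $x=s\omega/(2t)$. By (\ref{tail}), Lemma \ref{compare} and subadditivity, the positive part of $X^-_s$ has second moment at most $Cx^2$. If $\P(X^-_s<-x)\ge1/2$, this positive part has mean at least $x/2$ by (\ref{means}), and then $\P(X^-_s>0)\ge c$ by Cauchy--Schwarz. In all cases,
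$$\P(l_s-us\le-x)=\P(X^-_s\ge-x)\ge c_0,$$
with an absolute constant $c_0>0$. Choose $m$ with $(1-c_0)^m<\delta_0$, and take $s=qt/(2m)$. Every $u$-box of width $q\omega/(4m)-1$ and duration $S$ then has a leftward crossing with probability greater than $1-\delta_0$. For $\delta=1/(100m)$ and large $q$, this width exceeds $5W$. This contradicts Lemma \ref{criterion}, and (\ref{defect}) is proved.

Since $M^+_{qt}\le q\omega+R$, (\ref{restart}) gives
$$M^+_{2qt}\le2q\omega+R+\tilde R-\delta q\omega\,\one\{X^+_{qt}<(1-\delta)q\omega\},$$
where $\tilde R$ is a copy of $R$. Take expectations and fix $q$ large. We obtain $w(2qt)\le(1-\delta\delta_0/8)\,2q\,w(t)$ for all $t$. Iterating this inequality proves $(i.)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{width}$(iv.)$]
By $(i.)$, there is $k_0\ge4$ such that $vk/2\ge aw(k)+1$ for all $k\ge k_0$. Choose $k\in[k_0,n]$ at which $w(k)k^{-\eta}$ is at least half of its supremum over this interval. Then $w(k)\ge\frac12n^{-\eta}w(n)$, and
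\begin{equation}\label{regular}
w(s)\le2(s/k)^\eta w(k)\qquad\text{for }s\in[k_0,k].
\end{equation}
If $k$ is bounded by a constant, the crossing bounds are immediate. A path that does not jump gives a leftward crossing, and a path with a bounded number of jumps gives a rightward one. So we may assume that $k$ is as large as we wish in terms of $a$ and $\eta$. By (\ref{regular}) with $s=k_0$, $w(k)$ is then large too. We treat rightward crossings. The argument for leftward ones is the same, using $w^-$ and Lemma \ref{compare}.

Put $t=k/(2m)$ and $d=w(t)/8$. By $(i.)$, $md\ge cm^\varepsilon w(k)$. We fix the integer $m=m(a)$ so that $md\ge aw(k)+1$. As $w(t)\ge w(k)/(2m)$, we may assume $d\ge2$. The Paley--Zygmund inequality gives $\P(M^+_t>4d)\ge c_1$.

We next replace the supremum $M^+_t$ by the value of $X^+$ at a fixed time. For an integer $J$, $M^+_t$ is at most $\max_{0\le j<J}X^+_{jt/J}$ plus the maximum of $J$ copies of $M^+_{t/J}$. If $t/J\ge k_0$, then (\ref{regular}) gives $w(t/J)\le4mJ^{-\eta}w(t)$. By (\ref{tail}), we can thus fix $J=J(m,\eta)$ so that, for large $k$, the second maximum exceeds $2d$ with probability at most $c_1/2$. Consequently there is $s\le t$ with
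$$\P(X^+_s>2d)\ge c_1/(2J).$$

For $0\le j<m$, define two increasing events.
\begin{itemize}
\item $U_j$: some path $\gamma_j$ on $[0,ms]$ has position in $(jd-d/2,jd]$ at time $js$.
\item $V_j$: some path has position at most $jd-d/2$ at time $js$, and position at least $(j+1)d$ at time $(j+1)s$.
\end{itemize}
We have $\P(V_j)\ge c_1/(2J)$. By Lemma \ref{vertical}, with probability at least $1/2$ some path on $[0,ms]$ passes at time $js$ through a given interval of length $Cw(k)\le Cmd$. Translation invariance and a union bound give $\P(U_j)\ge c/m$. By Harris' inequality, all these events occur together with probability at least $c(a,\eta)>0$.

On their intersection, we show by induction that $X^+_{js}\ge jd$. This is clear for $j=0$. If it holds for $j$, then $\gamma_j(js)\le r_{js}$. By planarity, $(\gamma_j(js),js)$ can be reached from $(-\infty,0]\times\{0\}$. Now either $\gamma_j$ has position at least $(j+1)d$ at time $(j+1)s$, or it meets the path given by $V_j$. In both cases $X^+_{(j+1)s}\ge(j+1)d$.

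Thus $X^+_{ms}\ge aw(k)+1$ with probability at least $c(a,\eta)$. Since $ms\le k/2$, the proof is complete.
\end{proof}

\end{document}
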